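\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\def\bbR{{\mathbb R}}
\def\bbZ{{\mathbb Z}}
\def\cQ{{\mathcal Q}}
\def\cM{{\mathcal M}}

\begin{document}


\title[Sharp exceptional set estimates in $\bbR^3$]
{Sharp exceptional set estimates for restricted families of projections in $\bbR^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We obtain the best possible bound for the dimension of the set of exceptional parameters for projections onto planes in $\bbR^3$ whose normals run along a nondegenerate curve. We do the same for projections onto lines.
\end{abstract}

\maketitle

\section{Introduction and statement of results}

Let $\gamma:[0,1]\to S^2$ be a $C^{(2)}$ curve which is {\it nondegenerate} in the sense of K. F\"assler and T. Orponen \cite{FO}: the vectors $\gamma(t),\gamma'(t),\gamma''(t)$ are linearly independent for every $t$. The model is
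\begin{equation}\label{model}
\gamma(t)=\frac1{\sqrt2}(\cos t,\sin t,1).
\end{equation}
Write $\pi_t$ and $\rho_t$ for the orthogonal projections onto $\gamma(t)^\perp$ and onto the line spanned by $\gamma(t)$. Fix a Borel set $B\subset\bbR^3$ of Hausdorff dimension $\dim(B)=\alpha$. Using Fourier restriction, D. Oberlin and R. Oberlin \cite{OO} showed that for almost every $t$ the dimension of $\pi_t(B)$ is at least $3\alpha/4$ when $1\le\alpha\le2$, and at least $\min\{\alpha-1/2,2\}$ when $\alpha\ge2$. The almost everywhere problem has since been solved. There remains the question of the size of the exceptional sets
$$
E_s=\{t:\dim(\pi_t(B))<s\},\qquad E_s'=\{t:\dim(\rho_t(B))<s\}.
$$
The closest earlier results are these:

(a) Gan, Guo, Guth, Harris, Maldague, and Wang \cite{G6} prove that $\dim(E_s)\le\max\{0,1+s-\alpha\}$ for $s<2$. In particular $\dim(\pi_t(B))=\min\{\alpha,2\}$ for almost every $t$, as conjectured in \cite{FO}.

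(b) For $s\le\min\{\alpha,1\}$, Pramanik, Yang, and Zahl \cite{PYZ} prove that $\dim(E_s')\le s$, and Gan, Guth, and Maldague \cite{GGM} prove that $\dim(E'_s)\le\max\{0,1+(s-\alpha)/2\}$.

\noindent (Harris \cite{H} refines the last estimate to a statement about positive length, and Xie \cite{X} proves an analog for circular Furstenberg sets.) Here we determine the optimal bounds.

\begin{theorem}\label{planes}
If $0\le s\le\min\{\alpha,2\}$, then
\begin{equation}\label{mainP}
\dim(E_s)\le\max\Big\{0,\ s-\frac{2\alpha}3,\ 2s-\alpha-1\Big\}.
\end{equation}
For the curve \eqref{model} this is best possible for every $\alpha$ and $s$.
\end{theorem}

\begin{theorem}\label{lines}
If $0\le s\le\min\{\alpha,1\}$, then
\begin{equation}\label{mainL}
\dim(E'_s)\le\max\Big\{0,\ s-\frac{\alpha}3,\ 2s-\alpha\Big\}.
\end{equation}
For the curve \eqref{model} this is best possible for every $\alpha$ and $s$.
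\end{theorem}

\noindent For example, if $\alpha\le2$ then $\pi_t$ preserves the dimension of $B$ outside a set of dimension at most $\max\{\alpha/3,\alpha-1\}$, where (a) gives only $1$. The lower bound $3\alpha/4$ of \cite{OO} can fail only on a set of dimension at most $\alpha/12$. Our examples work for every nondegenerate curve when $s>1+\alpha/3$ in Theorem \ref{planes} and when $s>2\alpha/3$ in Theorem \ref{lines}. In the remaining ranges they use the arithmetic of conics, and we do not know whether particular curves admit smaller bounds.

The one deep result we use is the planar projection theorem of Ren and Wang \cite{RW}, whose almost regular case is due to Orponen and Shmerkin \cite{OS}. Let $|P|_\Delta$ be the number of dyadic $\Delta$-cubes meeting $P$. Call $P\ne\emptyset$ a $(\Delta,\beta,C)$-set if $|P\cap B(x,r)|_\Delta\le Cr^\beta|P|_\Delta$ for all $x$ and all $r\in[\Delta,1]$.

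\begin{theorem}\label{RW}
Given $0<\beta\le2$, $0<\ell\le1$, and $\epsilon>0$, there is $\zeta\in(0,\epsilon)$ such that the following holds for all small dyadic $\Delta$. Suppose $P\subset[0,1]^2$ is a $(\Delta,\beta,\Delta^{-\zeta})$-set, $\Theta\subset[-2,2]$ is a $(\Delta,\ell,\Delta^{-\zeta})$-set, and $P_\theta\subset P$ satisfies $|P_\theta|_\Delta\ge\Delta^\zeta|P|_\Delta$ for each $\theta\in\Theta$. Then, for some $\theta\in\Theta$,
$$
|\{z_2+\theta z_1:z\in P_\theta\}|_\Delta\ge\Delta^{\epsilon-\min\{\beta,(\beta+\ell)/2,1\}}.
$$
\end{theorem}

\noindent (This is the projection case of Theorem 4.1 in \cite{RW}. By double counting, a proportion $\gtrsim\Delta^\zeta$ of the squares meeting $P$ meet $P_\theta$ for a proportion $\gtrsim\Delta^\zeta$ of the slopes. One applies that theorem to these squares and the corresponding tubes.)

We will record the masses of boxes adapted to $\gamma$ in a function $h$ of three scale parameters. Theorem \ref{RW} yields two differential inequalities for $h$, and our main task is to integrate them. For $u=(a,b,c)\in\bbR^3$ we always write
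$$
p=p(u)=b-a,\qquad q=q(u)=c-b.
$$
We use $\vee$ and $\wedge$ for coordinatewise maximum and minimum, and we call $h$ {\it submodular} if $h(u\vee u')+h(u\wedge u')\le h(u)+h(u')$. Equivalently, the increments of $h$ in each variable are nonincreasing functions of the other variables.

\begin{theorem}\label{minimum}
Suppose $h:\bbR^3\to\bbR$ is Lipschitz and submodular, with $0\le\partial_ih\le1$. Suppose $g:[0,\infty)\to\bbR$ is Lipschitz, with $0\le g'\le1$, $g(0)=0$, and $g(r)\ge\tau r$ on $[0,1]$ for some $\tau>0$. Assume that, for almost every $u$,
\begin{align}
\partial_2h&\ge\min\{1,\partial_1h+g'(p)\}&&\text{if }p>\max\{q,0\},\ g'(p)>0,\ \partial_1h>0,\label{I}\\
\partial_3h&\ge\min\{1,\partial_2h+g'(q)\}&&\text{if }q>\max\{p,0\},\ g'(q)>0,\ \partial_2h>0.\label{II}
\end{align}
If $0\le\lambda_1\le\lambda_2\le\lambda_3\le1$ and $\lambda_{i+1}-\lambda_i\le\tau$ for $i=1,2$, then
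$$
h(u)-\lambda\cdot u\ge\min_{a\le v\le c}\big(h(v,v,v)-(\lambda_1+\lambda_2+\lambda_3)v\big)
$$
whenever $0\le a\le b\le c\le1$.
\end{theorem}

\noindent (Assembling a projection estimate from local ones goes back at least to \cite{HS}, and applying a lower dimensional theorem inside anisotropic boxes is familiar from decoupling \cite{BDG}. Submodularity for boxes with several independent scales is exploited in \cite{BH} and \cite{CPZ}. When $h$ is a sum of functions of one variable, Theorem \ref{minimum} is a relative of Mann's theorem \cite{M} on the density of sumsets. Our examples adapt those of Kaufman and Mattila \cite{KM}.)

In \S2 we deduce Theorems \ref{planes} and \ref{lines} from Theorems \ref{RW} and \ref{minimum}. In \S3 we prove Theorem \ref{minimum}, apart from an approximation lemma which is established in \S4.

\section{Proof of Theorems \ref{planes} and \ref{lines}}

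Given $0\le\alpha\le3$ and $0\le\tau\le1$, let $\lambda_i$ be the point of $[0,1]$ nearest to $\lambda_0+i\tau$, where $\lambda_0\in\bbR$ is chosen to make $\lambda_1+\lambda_2+\lambda_3=\alpha$. Then
\begin{equation}\label{exponents}
\begin{aligned}
\lambda_2+\lambda_3&=\min\Big\{\alpha,\ 2,\ \frac{2\alpha}3+\tau,\ \frac{\alpha+1+\tau}2\Big\},\\
\lambda_3&=\min\Big\{\alpha,\ 1,\ \frac\alpha3+\tau,\ \frac{\alpha+\tau}2\Big\}.
\end{aligned}
\end{equation}
Indeed, each entry on the right is an upper bound because $\lambda_{i+1}-\lambda_i\le\tau$. One of them is attained because $\lambda_{i+1}-\lambda_i=\tau$ whenever $\lambda_i>0$ and $\lambda_{i+1}<1$.

Put $u^*=(0,1,1)$ in the case of planes and $u^*=(0,0,1)$ in the case of lines. Suppose that $\mu$ is a probability measure on a compact set $B$, that $\nu$ is a probability measure on $[0,1]$, and that
\begin{equation}\label{frostman}
\mu\big(B(x,r)\big)\lesssim r^\alpha,\qquad\nu\big(B(t,r)\big)\lesssim r^\tau
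\end{equation}
with $\tau>0$. Suppose also that, for $\nu$-almost every $t$, the relevant projection of $B$ has $\mathcal H^s$ measure zero. We will show that
\begin{equation}\label{goal}
s\ge\lambda\cdot u^*.
\end{equation}
By \eqref{exponents}, Frostman's lemma, and the countable stability of dimension, this implies \eqref{mainP} and \eqref{mainL}. (Frostman's lemma applies to the parameters because, for compact $B$, those $t$ for which the projection is $\mathcal H^s$-null form a $G_\delta$ set.)

We may work on a short subarc, and we may change the parameter and make a linear change of variables in $\bbR^3$. So for planes we assume that $\gamma(t)$ is a multiple of $(1,t,\phi(t))$, where $\phi$ is $C^{(2)}$ on $[0,1]$ and $0<m\le|\phi''|\le1$, and we set
$$
y_1=x_1,\qquad y_2=tx_1-x_2,\qquad y_3=x_3-\phi(t)x_1+\phi'(t)y_2.
$$
For lines we assume that $\gamma(t)$ is a multiple of $(\phi(t),t,1)$, and we set
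$$
y_1=x_1,\qquad y_2=x_2+\phi'(t)x_1,\qquad y_3=x_3+tx_2+\phi(t)x_1.
$$
Up to an invertible linear map, $\pi_t$ is $(y_2,y_3)$ in the first case and $\rho_t$ is $y_3$ in the second. In both cases Taylor's theorem gives
\begin{equation}\label{frame}
y_2(t)=y_2(t_0)+\theta_1y_1,\qquad y_3(t)=y_3(t_0)+\theta_2\,y_2(t_0)+\theta_3y_1.
\end{equation}
Here $\theta_1,\theta_2$ are $t-t_0$ and $\phi'(t)-\phi'(t_0)$ in some order, and $|\theta_3|\le|t-t_0|^2$.

For a positive integer $n$ and $u=(u_1,u_2,u_3)\in\bbR^3$, let $\cQ_u(t)$ be the partition of $\bbR^3$ obtained by specifying, for each $i$, the dyadic interval of length $2^{-\lfloor nu_i\rfloor}$ which contains $y_i$. Let $Q_u(x,t)$ be the atom containing $x$, and let $I_r(t)$ be the dyadic interval of length $2^{-\lfloor nr\rfloor}$ containing $t$. Define
$$
h_n(u;x,t)=-\tfrac1n\log_2\mu\big(Q_u(x,t)\big),\qquad g_n(r;t)=-\tfrac1n\log_2\nu\big(I_r(t)\big).
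$$
Let $\Omega_n=\{(x,t):h_n(u^*;x,t)\le s\}$. For $\nu$-almost every $t$ we can cover $B$ by atoms of the partitions $\cQ_{u^*}(t)$, of arbitrarily large generations $n_j$, with $\sum_j2^{-n_js}$ arbitrarily small. Thus almost every $(x,t)$ lies in infinitely many $\Omega_n$, and so $(\mu\times\nu)(\Omega_n)\ge n^{-2}$ for infinitely many $n$.

We need two inequalities, both obtained by summing over atoms. If each atom of a partition $\mathcal A$ meets at most $K$ atoms of a partition $\mathcal B$ within the support of $\mu$, then
\begin{equation}\label{atoms}
\int\frac{\mu(\mathcal A(x))}{\mu(\mathcal B(x))}\,d\mu(x)\le K,
\end{equation}
and similarly for $\nu$. Also, since $\cQ_{u\vee u'}$ is the common refinement of $\cQ_u$ and $\cQ_{u'}$, and both of these refine $\cQ_{u\wedge u'}$,
\begin{equation}\label{atoms2}
\int\frac{\mu(Q_u(x,t))\,\mu(Q_{u'}(x,t))}{\mu(Q_{u\vee u'}(x,t))\,\mu(Q_{u\wedge u'}(x,t))}\,d\mu(x)\le1.
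\end{equation}
In either inequality the integrand is at most $2^{\sqrt n}$ times the right side outside a set of measure $2^{-\sqrt n}$, which is negligible compared with $\Omega_n$.

In particular, each $h_n(u;\cdot)$ and $g_n(r;\cdot)$ is bounded independently of $n$ outside a negligible set. We now use the pigeonhole principle and a diagonal argument to pass to a subsequence and to subsets, still called $\Omega_n$, of measure at least $n^{-3}$. These can be chosen so that, for all rational $u$ and $r\ge0$,
$$
\sup_{\Omega_n}|h_n(u;\cdot)-h(u)|\to0,\qquad\sup_{\Omega_n}|g_n(r;\cdot)-g(r)|\to0
$$
for certain constants $h(u)$ and $g(r)$. These are nondecreasing in each variable, and $1$-Lipschitz in each variable by \eqref{atoms}. They therefore extend to all real arguments, and by monotonicity the convergence is locally uniform. By \eqref{atoms2}, $h$ is submodular. By \eqref{frostman} and the choice of $\Omega_n$,
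$$
g(0)=0,\qquad g(r)\ge\tau r,\qquad h(v,v,v)\ge\alpha v,\qquad h(u^*)\le s.
$$
So \eqref{goal} will follow from Theorem \ref{minimum} once we verify \eqref{I} and \eqref{II}.

We treat these together, putting $i=1$, $r=p$ for \eqref{I} and $i=2$, $r=q$ for \eqref{II}. Suppose $u$ is a point of differentiability of $h$ satisfying the conditions listed there. Let $\ell=g'(r)$ and $\beta=\partial_ih(u)+\partial_{i+1}h(u)$. Fix $\epsilon>0$ and take $\zeta$ from Theorem \ref{RW}. Choose $0<L<|p-q|$ so small that $h$ and $g$ are within $\zeta L/20$ of their linearizations on $u+[0,L]^3$ and on $[r,r+L]$. Put $\Delta=2^{-\lfloor nL\rfloor}$.

Let $t_0$ denote the left endpoint of $I_r(t)$. The points
$$
u^j=u+\tfrac jn(e_i+e_{i+1}),\qquad0\le j\le nL,
$$
satisfy $p(u^j),q(u^j)\le r$. So, by \eqref{frame}, each atom of $\cQ_{u^j}(t)$ meets $O(1)$ atoms of $\cQ_{u^j}(t_0)$, and conversely. By \eqref{atoms}, after discarding a negligible part of $\Omega_n$, we have $h_n(u^j;x,t_0)=h(u^j)+o(1)$ on $\Omega_n$, uniformly in $j$.

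Now choose an interval $I=I_r(t)$ and an atom $Q\in\cQ_u(t_0)$ such that $\Omega_n$ has relative measure at least $n^{-4}$ in $Q\times I$. Restrict $\Omega_n$ to $Q\times I$, and normalize $\mu|_Q$ and $\nu|_I$. Map $Q$ to $[0,1)^2$ by rescaling $(y_i(t_0),y_{i+1}(t_0))$. Let $P_t$ be the image of the $t$-section of $\Omega_n$, and let $P=\bigcup_tP_t$. Dyadic squares of side $2^{-j}\ge\Delta$ correspond to atoms of $\cQ_{u^j}(t_0)$. So, for large $n$, each one that meets $P$ has normalized mass within a factor $\Delta^{-\zeta/10}$ of $2^{-j\beta}$. Likewise, each dyadic interval of length $2^{-j}|I|$ containing a $t$ with $P_t\ne\emptyset$ has normalized mass within a factor $\Delta^{-\zeta/10}$ of $2^{-j\ell}$.

The $t$ whose sections have normalized measure at least $n^{-4}/2$ form a set of normalized measure at least $n^{-4}/2$. Select one such $t$ from each dyadic interval of length $\Delta|I|$ which contains one. Let $\Theta$ consist of the corresponding numbers
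$$
\theta=2^{\lfloor nu_{i+1}\rfloor-\lfloor nu_i\rfloor}\theta_i\in[-2,2].
$$
The mass estimates show that $P$, $\Theta$, and the selected $P_t$ satisfy the hypotheses of Theorem \ref{RW} when $n$ is large.

On the other hand, \eqref{frame} shows that on $Q$ the function $2^{\lfloor nu_{i+1}\rfloor}y_{i+1}(t)$ equals $z_2+\theta z_1$, up to a constant and an error $O(\Delta)$. (The error arises only for $i=2$, where it is $O(2^{-n(q-p)})$.) The $t$-section of $\Omega_n$ lies in $O(1)$ atoms of $\cQ_u(t)$, each of $\mu$-measure $2^{-n(h(u)+o(1))}$. Each atom of $\cQ_{u+Le_{i+1}}(t)$ which it meets has $\mu$-measure $2^{-n(h(u+Le_{i+1})+o(1))}$. Therefore
$$
|\{z_2+\theta z_1:z\in P_t\}|_\Delta\le\Delta^{-\partial_{i+1}h(u)-\zeta}.
$$
Comparing with Theorem \ref{RW} and letting $\epsilon\to0$ gives
$$
\partial_{i+1}h(u)\ge\min\{\beta,(\beta+\ell)/2,1\}.
$$
Since $\partial_{i+1}h(u)<\beta$, this is \eqref{I} or \eqref{II}. Thus \eqref{mainP} and \eqref{mainL} are proved.

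We turn to sharpness. Fix a rapidly increasing sequence of integers $n_j$. Let $F_0=\{0\}$ and, for $0<\beta\le1$, let
$$
F_\beta=\big\{x\in[0,1]:\operatorname{dist}\big(x,2^{-\lfloor\beta n_j\rfloor}\bbZ\big)\le2^{-n_j}\text{ for all }j\big\}.
$$
Then $\dim(F_\beta)=\beta$; see \cite[Chapter 4]{F}. With $\lambda$ as in \eqref{exponents}, put $B=F_{\lambda_1}\times F_{\lambda_2}\times F_{\lambda_3}$. The product inequality and the coverings at the scales $2^{-n_j}$ show that $\dim(B)=\alpha$.

For the curve \eqref{model} we may take $\phi(t)=t^2/2$. Then $y_i$ is a linear combination of the terms $t^{i-l}x_l$, $l\le i$, with coefficients in $\frac12\bbZ$. Suppose $t\in F_\tau$, $x\in B$, and $\lambda_i<1$. For each $l\le i$, either $x_l=0$ or $\lambda_i=\lambda_l+(i-l)\tau$. Hence $y_i$ is within $O(2^{-n_j})$ of $2^{-\lfloor\lambda_in_j\rfloor-1}\bbZ$. It follows that $y_i(B)$ is covered by $O(2^{\lambda_in_j})$ intervals of length $2^{-n_j}$, and this is trivially true also when $\lambda_i=1$. So, in the two cases respectively,
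$$
\dim(\pi_t(B))\le\lambda_2+\lambda_3,\qquad\dim(\rho_t(B))\le\lambda_3\qquad(t\in F_\tau).
$$
By \eqref{exponents}, $F_\tau$ lies in the exceptional set whenever $\tau$ is less than the right side of \eqref{mainP} or \eqref{mainL}. The form of $\phi$ plays no role for planes if $\lambda_3=1$, or for lines if $\lambda_1=0$, and this gives the ranges mentioned in \S1. The proofs of Theorems \ref{planes} and \ref{lines} are now complete.

\section{Proof of Theorem \ref{minimum}}

We first replace $h$ and $g$ by functions whose derivatives take only the values $0$ and $1$. Let $H:\bbR^3\to\bbR$ be continuous, submodular, and affine on each piece of a locally finite polyhedral decomposition, with $\partial_iH\in\{0,1\}$. Let $G\subset[0,\infty)$ be a finite union of disjoint compact intervals of positive length. We say that $(H,G)$ is {\it sorted} if there is $\eta>0$ such that, for almost every $u$,
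\begin{equation}\label{sorted}
\begin{aligned}
\partial_1H\le\partial_2H&\quad\text{if }p\in G\text{ and }q<p+\eta,\\
\partial_2H\le\partial_3H&\quad\text{if }q\in G\text{ and }p<q+\eta.
\end{aligned}
\end{equation}
Write $\Gamma(r)=|G\cap[0,r]|$. Lemma \ref{second} in \S4 provides, for each $\kappa>0$, a sorted pair with
\begin{equation}\label{approx}
|H-h|\le\kappa,\qquad\Gamma(r)\ge g(r)-2\kappa\quad(0\le r\le1).
\end{equation}

Our induction will involve points whose coordinates are not increasing. To any $u=(a,b,c)$ we attach the polygonal arc
$$
A_u=\{(v\vee a,\,v,\,v\wedge c):a\wedge b\le v\le b\vee c\}.
$$
If $a\le b\le c$ this is the diagonal segment in Theorem \ref{minimum}. Call its endpoints $u_-$ and $u_+$, so that $u_-\le u\le u_+$. Put
$$
R(u)=\max\{p,q,0\},\qquad N(u)=\max\{p,0\}+\max\{q,0\}.
$$
Thus $N(u)$ is the length of the parameter interval, and $A_u=\{u\}$ if $R(u)=0$. The letter $\lambda$ will denote a vector with $0\le\lambda_1\le\lambda_2\le\lambda_3\le1$, and we set
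$$
\sigma(\lambda)=\max\{\lambda_2-\lambda_1,\lambda_3-\lambda_2\},
$$
$$
k_\lambda(u)=H(u)-\lambda\cdot u,\qquad D_\lambda(u)=\min_{A_u}k_\lambda-k_\lambda(u).
$$

\begin{proposition}\label{binary}
Suppose $(H,G)$ is sorted and $0\in G$. If $\Gamma(r)\ge\sigma(\lambda)r$ for $0\le r\le R(u)$, then $D_\lambda(u)\le0$.
\end{proposition}

We will also use a shifted form of this statement. Let $x$ be the left endpoint of a component of $G$. The function $H(a-x,b,c+x)$ and the set $(G-x)\cap[0,\infty)$ form a sorted pair. Suppose $\Gamma(r)-\Gamma(x)\ge\sigma(\lambda)(r-x)$ for $x\le r\le R(u)$. Applying the proposition to the shifted pair at $(a+x,b,c-x)$ produces a point $u'=((v-x)\vee a,v,(v+x)\wedge c)$, with $a\wedge b\le v\le b\vee c$, such that
\begin{equation}\label{shift}
k_\lambda(u')\le k_\lambda(u),\qquad R(u')\le x,\qquad A_{u'}\subset A_u.
\end{equation}

Theorem \ref{minimum} follows quickly. By continuity we may assume that $\sigma(\lambda)<\tau'<\tau$. Take $(H,G)$ as in \eqref{approx}, and let $x$ minimize $\Gamma(x)-\tau'x$ on $[0,1]$. Then $x\le2\kappa/(\tau-\tau')$. For small $\kappa$ we have $x<1$, so $x$ is the left endpoint of a component of $G$. The point $u'$ in \eqref{shift} is within $O(x)$ of $A_u$, and it remains only to let $\kappa\to0$.

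For the rest of this section $(H,G)$ is sorted and $[0,r_0]$ is the first component of $G$. We say that $H$ has {\it full slope} along an increasing path if its increments there equal those of $a+b+c$. One-sided derivatives are written $\partial_i^\pm H$. The proof of Proposition \ref{binary} rests on four observations.

(i) {\it Duality.} Put $\bar u=(-c,-b,-a)$ and
\begin{equation}\label{dual}
H^*(u)=H(\bar u)+a+b+c,\qquad\lambda^*=(1-\lambda_3,1-\lambda_2,1-\lambda_1).
\end{equation}
Then $(H^*,G)$ is sorted, $\sigma(\lambda^*)=\sigma(\lambda)$, and $H^*(u)-\lambda^*\cdot u=k_\lambda(\bar u)$. The map $u\mapsto\bar u$ interchanges $p$ and $q$ and carries $A_u$ to $A_{\bar u}$.

(ii) If $p>0$ and $\partial_1^+H(u)=0$, then a slight increase in $a$ lowers $N$, does not raise $R$, and does not lower $D_\lambda$. The same is true of a slight decrease in $c$ if $q>0$ and $\partial_3^-H(u)=1$.

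(iii) Let $\cM_1$ be the set of $u$ with $p=R(u)$ which lie in a closed piece where $\partial_1H=1$. Let $\cM_3$ be the set of $u$ with $q=R(u)$ which lie in a closed piece where $\partial_3H=0$. These sets are closed, and duality interchanges them. By submodularity, the union of the closed pieces where $\partial_1H=1$ is stable under decreasing $b$ or $c$. So if $u\in\cM_1$, the path
\begin{equation}\label{path}
b'\mapsto\big(a,\,b',\,c\wedge(2b'-a)\big),\qquad a\le b'\le b,
\end{equation}
runs from $u_-$ to $u$ inside $\cM_1$. The arcs of its points lie in $A_u$. Moreover, $H$ has full slope on it wherever $b'-a\in G$. To see this, translate the path by a small generic vector which moves $u$ into the interior of a piece where $\partial_1H=1$. Then $\partial_1H=1$ along the translate, so \eqref{sorted} applies, and we let the vector tend to $0$.

(iv) Suppose $\partial_1H(\cdot,b_0,c_0)=1$ on an open interval $J$. Then $H$ has full slope on any part of an arc whose points $z$ satisfy $z_1=z_2\in J$, $z_2\le b_0$, and $z_3\le c_0$. This follows in the same way from $[0,r_0]\subset G$, using small generic translations $w$ with $w_1<w_2<w_3<0$. Dually, if $\partial_3H(a_0,b_0,\cdot)=0$ on $J$, then $H$ is constant on any part of an arc where $z_2=z_3\in J$, $z_1\ge a_0$, and $z_2\ge b_0$.

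All the points constructed below from a given $u$ lie between $u_-$ and $u_+$. So, when arguing by contradiction, we may fix a cube $[-K,K]^3$ containing a counterexample and make all extremal choices within it. By (ii), among the points with $R\le T$ and $D_\lambda\ge d>0$, one with least $N$ belongs to $\cM_1\cup\cM_3$. Thus, to prove that $D_\lambda\le0$ whenever $R\le T$, it is enough to consider points of $\cM_1\cup\cM_3$. With (i) and (iii), this already gives
\begin{equation}\label{short}
D_\lambda(u)\le0\quad\text{if }R(u)\le r_0.
\end{equation}
We next treat the extreme values of $\lambda$.

\begin{lemma}\label{corner}
Suppose $\lambda_1=0$ and $\lambda_3=1$, and suppose that $E(r)\doteq\Gamma(r)-\sigma(\lambda)r$ is positive on $(0,T]$. Then $D_\lambda(u)\le0$ whenever $R(u)\le T$.
\end{lemma}

\begin{proof}
We may assume that $T>r_0$. We drop the subscript $\lambda$ and note that $\sigma\doteq\max\{\lambda_2,1-\lambda_2\}<1$. We will prove the stronger inequality
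$$
D(u)+E(R(u))\le0\qquad\text{for }u\in\cM_1\cup\cM_3,\ R(u)\le T.
$$
If this fails, choose $d$ with $0<d<\min_{[r_0,T]}E$ such that the left side is at least $d$ at some such point. Among the points where it is, choose $u$ with least $N+R$. Then $R=R(u)>0$, and by duality we may assume that $u\in\cM_1$.

Suppose that $p>q$, or that $G$ contains an interval $(R-\epsilon,R)$. Move back along \eqref{path}, lowering $b$ by a small $\epsilon$. By (iii), $k$ decreases by at least
$$
\Gamma(R)-\Gamma(R-\epsilon)-\lambda_2\epsilon\ge E(R)-E(R-\epsilon).
$$
This contradicts the choice of $u$. So $p=q$, and $E(R-\epsilon)=E(R)+\sigma\epsilon$ for small $\epsilon$. Decreasing $c$ keeps $u$ in $\cM_1$, so (ii) forces $\partial_3^-H(u)=0$. Then $u\in\cM_3$, and the dual argument gives $\partial_1^+H(u)=1$.

We claim that $k$ attains its minimum on $A_u$ only at endpoints. Let $a<v\le b$ and $u'=(a,v,v)\in\cM_1$. Since $\lambda_1=0$, we have $k(v,v,v)\ge k(u')$. If $v-a\le r_0$, then (iii) gives
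$$
k(u')=k(a,a,a)+(1-\lambda_2)(v-a)>\min_{A_u}k.
$$
If $v-a>r_0$, then the minimality of $u$ gives
$$
k(u')>\min_{A_{u'}}k+E(v-a)-d>\min_{A_u}k.
$$
The range $b\le v<c$ is dual, so the claim holds.

By (iv), the function $v\mapsto k(v,v,v)$ has slope $2-\lambda_2$ just to the right of $a$ and slope $-(1+\lambda_2)$ just to the left of $c$. Both slopes have absolute value at least $2-\sigma$. Let $u''=(a+\epsilon,b,c-\epsilon)$, which lies in $\cM_1$ for small $\epsilon$. Then, by the claim,
$$
\min_{A_{u''}}k\ge\min_{A_u}k+(2-\sigma)\epsilon.
$$
Also $k(u'')\le k(u)+2\epsilon$ and $E(R(u''))=E(R)+\sigma\epsilon$. Hence $D(u'')+E(R(u''))\ge d$, again contradicting the choice of $u$.
\end{proof}

We now prove Proposition \ref{binary} by induction on the number of components of $G$. The idea is to shrink a counterexample while enlarging $\lambda$, which is possible unless Lemma \ref{corner} applies.

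Call $(\lambda,u)$ {\it admissible} if it satisfies the hypothesis of the proposition, and suppose that some admissible pair has $D_\lambda(u)>0$. The admissible pairs with $u$ in our cube form a compact set. By \eqref{short}, $D_\lambda(u)/N(u)$ attains a positive maximum there. Among the maximizers choose $(\lambda,u)$ with least $N+R$, and write $R=R(u)>r_0$. Then no admissible pair can have
\begin{equation}\label{better}
D_{\lambda'}(u')\ge D_\lambda(u),\qquad N(u')\le N(u),\qquad R(u')\le R
\end{equation}
with one of the last two inequalities strict. In particular, by (ii),
\begin{equation}\label{hole}
\partial_3^-H(u)=0\quad\text{if }q>0.
\end{equation}

First, $k_\lambda$ attains its minimum on $A_u$ only at endpoints. For suppose that it does so at an interior point $z$. The arcs of $u\wedge z$ and $u\vee z$ are the two parts into which $z$ divides $A_u$, and neither point has a larger value of $R$ than $u$. Submodularity gives
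$$
D_\lambda(u\wedge z)+D_\lambda(u\vee z)\ge D_\lambda(u).
$$
Since $N(u\wedge z)+N(u\vee z)=N(u)$, both points maximize $D_\lambda/N$, contrary to the choice of $u$.

Secondly, let $\sigma_0=\min_{0<r\le R}\Gamma(r)/r$, so that $\sigma(\lambda)\le\sigma_0$ and $0<\sigma_0<1$. Suppose this minimum is attained at some $x<R$. Then $x$ is the left endpoint of a component of $G$ other than the first, and $\Gamma(r)-\Gamma(x)\ge\sigma_0(r-x)$ on $[x,R]$. The induction hypothesis yields \eqref{shift}, and so a pair as in \eqref{better}. We conclude that
\begin{equation}\label{strict}
\Gamma(r)>\sigma_0r\quad(0<r<R),\qquad\Gamma(R)=\sigma_0R.
\end{equation}
It follows that $\Gamma$ is constant on an interval ending at $R$. Since also $\Gamma(r)=r$ near $0$, for all $\theta>1$ close enough to $1$ we have
\begin{equation}\label{gain}
\Gamma(r)\ge\theta\sigma_0r\qquad(0\le r\le R/\theta).
\end{equation}

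For such $\theta$ let
$$
u'=(a,b',c')=u_-+(u-u_-)/\theta.
$$
Here $u_-=(a,a\wedge b,a\wedge b\wedge c)$. One checks that $R(u')=R/\theta$ and $N(u')=N(u)/\theta$, and that $A_{u'}$ coincides with $A_u$ in a neighborhood of $u_-$ which does not depend on $\theta$.

If $\lambda_1=0$ and $\lambda_3=1$, then \eqref{strict} and Lemma \ref{corner} give $D_\lambda(u')\le0$. Letting $\theta\to1$ gives a contradiction. So, by duality, we may assume that $\lambda_3<1$. Then $(\theta\lambda,u')$ is admissible for $\theta$ near $1$, by \eqref{gain}. Let $z$ minimize $k_{\theta\lambda}$ on $A_{u'}$. Along some sequence $\theta\downarrow1$, the point $z$ converges to a minimizer of $k_\lambda$ on $A_u$, hence to $u_-$ or $u_+$.

Suppose that $z\to u_-$. The function $k_\lambda$ is affine and strictly increasing on an initial segment of $A_u$. So is $k_{\theta\lambda}$ for $\theta$ near $1$, and therefore $z=u_-$. Since $H(u')\le H(u)$,
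$$
D_{\theta\lambda}(u')=H(u_-)-H(u')+\lambda\cdot(u-u_-)\ge D_\lambda(u).
$$
This is a pair as in \eqref{better}.

Suppose instead that $z\to u_+$. Write $v=z_2$ and $u''=u'\wedge z$. Then $(\theta\lambda,u'')$ is admissible, and $A_{u''}$ is the part of $A_{u'}$ ending at $z$. We claim that, for $\theta$ near $1$,
\begin{equation}\label{end}
H(z)-H(u'')\ge H(u_+)-H(u),\qquad\theta(z-u'')\le u_+-u.
\end{equation}

If $q>0$, then $z=(v\vee a,v,v)$ and $u''=(a,b',v)$. By \eqref{hole} and (iv), $H(z)=H(u_+)$, while $H(u'')\le H(u)$. The second inequality in \eqref{end} holds because $v\le c'$, $\theta(c'-b')=q$, and $\theta(c'-a)\le c-a$.

If $q\le0$, then $u_+=(b,b,c)$, $z=(v,v,v\wedge c')$, and $u''=(a,v,v\wedge c')$. We must have $\partial_1^-H(u_+)=0$. Otherwise (iv) would make $k_\lambda$ nondecreasing on a final segment of $A_u$, and there would be an interior minimizer. So, by submodularity,
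$$
H(z)-H(u'')\ge H(v,b,c)-H(u)=H(u_+)-H(u).
$$
Also $\theta(v-a)\le p$. This proves \eqref{end}.

It follows from \eqref{end} that
$$
D_{\theta\lambda}(u'')=k_{\theta\lambda}(z)-k_{\theta\lambda}(u'')\ge k_\lambda(u_+)-k_\lambda(u)=D_\lambda(u).
$$
Once more we have a pair as in \eqref{better}. This contradiction proves Proposition \ref{binary}, and with it Theorem \ref{minimum}.

\section{Two lemmas}

It remains to construct the sorted pair in \eqref{approx}. Throughout this section $h$ and $g$ are as in Theorem \ref{minimum}, and $x^+=\max\{x,0\}$. The function $h^*$ defined as in \eqref{dual} satisfies the same hypotheses as $h$.

The inequalities \eqref{I} and \eqref{II} hold on opposite sides of the plane $p=q$. The point of the first lemma is that submodularity allows us to use both of them on that plane.

\begin{lemma}\label{first}
Suppose $0<\ell\le1$, $0<2\eta<L$, and $p=p(u)>L+\eta$. Put
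$$
\mathcal E=\eta+\frac1\ell\int_{p-L-\eta}^p|g'-\ell|.
$$

{\rm(a)} Suppose $p\ge q$ and $h(u+\eta e_1)-h(u)\ge\xi\eta$ with $\xi>0$. Then, with $L'=(2L-p+q)^+$,
$$
h(u)-h\big(u-(0,L,L')\big)\ge\min\{1,\xi+\ell\}L+\min\{1,\xi+2\ell\}L'-O(\mathcal E).
$$

{\rm(b)} Suppose $p\ge q+2L$ and $h(u)-h(u-\eta e_2)<\eta$. Then
$$
h(u+Le_1)-h(u)\le(1-\ell)L+O(\mathcal E).
$$
\end{lemma}

\begin{proof}
For (a), let $S$ be the set of $a'\in(a,a+\eta)$ with $\partial_1h(a',b,c)\ge\xi$. It has positive measure. Put $\chi_j(r)=\min\{1,\xi+jg'(r)\}$ if $g'(r)>0$, and $\chi_j(r)=0$ otherwise. By submodularity and \eqref{I},
\begin{equation}\label{lane}
\partial_2h(a',b',c')\ge\chi_1(b'-a')
\end{equation}
almost everywhere in the set where $a'\in S$, $a'<b'<b$, and $c'<c\wedge(2b'-a')$.

Choose a sequence $\delta\downarrow0$ such that, for almost every $(b',c')$ with $b'<c'$, the function $h$ is differentiable and satisfies \eqref{I} and \eqref{II} at all the points $(2b'-c'\pm\delta,b',c')$. For $i=2,3$, submodularity shows that the values of $\partial_ih$ at these points converge monotonically to limits $X_i^\pm(b',c')$, and that $X_i^-\ge X_i^+$. By bounded convergence, both $X_2^-+2X_3^-$ and $X_2^++2X_3^+$ equal the distributional derivative of $h(2b'-c',b',c')$ in the direction $(1,2)$. Hence $X_i^-=X_i^+\doteq X_i$ almost everywhere.

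Apply \eqref{lane} at the points with the minus sign, and use the continuity of translation in $L^1$. This gives $X_2\ge\chi_1(c'-b')$ almost everywhere in the set where $2b'-c'\in S$, $b'<b$, and $b'<c'<c$. Applying \eqref{II} at the points with the plus sign then gives $X_3\ge\chi_2(c'-b')$ there.

Now, for almost every $a'\in S$, consider the path
$$
b'\mapsto\big(a',b',c\wedge(2b'-a')\big),\qquad b-L\le b'\le b.
$$
On its slanted part the derivative of $h$ is at least $(\chi_1+2\chi_2)(b'-a')$. On the rest it is at least $\chi_1(b'-a')$, as we see by integrating \eqref{lane} and letting $c'\uparrow c$. The endpoints of the path are within $O(\eta)$ of $u-(0,L,L')$ and $u$. Since $\chi_j\ge\min\{1,\xi+j\ell\}-2|g'-\ell|/\ell$, (a) follows.

For (b), the set of $b'\in(b-\eta,b)$ with $\partial_2h(a,b',c)<1$ has positive measure. For such $b'$, submodularity gives $\partial_2h(a',b',c')<1$ when $a'\ge a$ and $c'\ge c$. If also $a'\le a+L$ and $c'$ is close to $c$, then \eqref{I} gives $\partial_1h(a',b',c')\le1-g'(b'-a')$ almost everywhere. Integrate in $a'$ and let $c'\downarrow c$.
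\end{proof}

\begin{lemma}\label{second}
For every $\kappa\in(0,1)$ there is a sorted pair $(H,G)$ satisfying \eqref{approx}.
\end{lemma}

\begin{proof}
Let $1/\epsilon$ be a large integer and put $\eta=\epsilon^2$. The symbol $o(1)$ refers to $\epsilon\to0$ with $\kappa$ fixed. Define
\begin{align*}
h_\epsilon(w)&=\min_{v\in\bbR^3}\Big(h(v)+\frac{|w-v|^2}{2\epsilon}\Big),\\
H(u)&=\min_{w\in\eta\bbZ^3}\Big(h_\epsilon(w)+\sum_{i=1}^3(u_i-w_i)^+\Big).
\end{align*}
A convex function of the difference of two variables is submodular. So, taking the $\vee$ and $\wedge$ of two minimizers as competitors, we see that $h_\epsilon$ and $H$ are submodular. The function $h_\epsilon$ is nondecreasing and $1$-Lipschitz in each variable. Hence the second minimum may be restricted to the vertices of a lattice cube containing $u$. Thus $H$ is piecewise affine, $\partial_iH\in\{0,1\}$, and $|H-h|=O(\epsilon)$.

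Divide $[0,1)$ into half-open intervals $J$ of length $\epsilon$. Let $\ell_J$ be the average of $g'$ on $J$, and let $\tilde J$ be the $20\epsilon$-neighborhood of $J$. By the continuity of translation in $L^1$, after discarding intervals of total length $o(1)$ we have, uniformly,
\begin{equation}\label{regular}
\tilde J\subset(0,\infty),\qquad\int_{\tilde J}|g'-\ell_J|=o(\epsilon).
\end{equation}
Discard also those $J$ with $\ell_J\le\kappa$. Writing $\{\cdot\}$ for the fractional part, let $G$ consist of the points $r$ of the remaining intervals $J$ which satisfy $\{r/\eta\}\le\ell_J-\kappa$. Then \eqref{approx} holds for small $\epsilon$.

Applied to $h^*$, this construction produces $H^*(u-(\epsilon,\epsilon,\epsilon))+3\epsilon/2$. So it is enough to verify the first line of \eqref{sorted}. Suppose it fails at a point $u$ of differentiability with no coordinate in $\eta\bbZ$. Thus $\partial_1H(u)=1$, $\partial_2H(u)=0$, $q<p+\eta$, and $p\in G\cap J$ for some $J$. Put $\ell=\ell_J$, $\beta_1=\{a/\eta\}$, and $\beta_2=\{b/\eta\}$. Then
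\begin{equation}\label{phase}
0<\beta_1,\beta_2<1,\qquad\beta_2-\beta_1\le\ell-\kappa.
\end{equation}

Let $w$ be a minimizing vertex for $H(u)$, so that $w_1<a$ and $w_2>b$. Comparison with the adjacent vertices gives
$$
h_\epsilon(w+\eta e_1)-h_\epsilon(w)\ge\beta_1\eta,\qquad h_\epsilon(w-\eta e_2)-h_\epsilon(w)\ge-\beta_2\eta.
$$
Let $v=w-\epsilon\xi$ be a minimizer for $h_\epsilon(w)$. Then
\begin{equation}\label{sub}
h(v+z)-h(v)\ge\xi\cdot z-|z|^2/(2\epsilon)\qquad(z\in\bbR^3),
\end{equation}
and in particular $\xi\in[0,1]^3$. The increment $h_\epsilon(w+z)-h_\epsilon(w)$ is at most $h(v+z)-h(v)$, and also at most $\xi\cdot z+|z|^2/(2\epsilon)$. Therefore
\begin{equation}\label{steps}
h(v+\eta e_1)-h(v)\ge\beta_1\eta,\qquad h(v-\eta e_2)-h(v)\ge-\beta_2\eta,
\end{equation}
and
\begin{equation}\label{xi}
\xi_1\ge\beta_1-\epsilon,\qquad\xi_2\le\beta_2+\epsilon.
\end{equation}
Finally, $q<p+\eta$ gives
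\begin{equation}\label{side}
\omega\doteq\frac{p(v)-q(v)}\epsilon\ge\xi_1-2\xi_2+\xi_3-o(1).
\end{equation}

Fix $\theta>0$ small compared with $\kappa^2$. If $h(v-\delta e_3)=h(v)-\delta$ for some $\delta>0$, then \eqref{sub}, \eqref{steps}, and \eqref{side} remain true with $v-\delta e_3$ in place of $v$. We lower $v_3$ in this way for as long as possible, stopping if $\omega\ge2\theta^2$. We may thus assume that either $\omega\ge2\theta^2$, or else
\begin{equation}\label{caseb}
\omega<2\theta^2\quad\text{and}\quad h(v)-h(v-\eta e_3)=\beta_3\eta\ \text{ with }\beta_3<1.
\end{equation}
In each of the following applications of Lemma \ref{first} the interval of integration lies in $\tilde J$. So $\mathcal E=o(\epsilon)$ by \eqref{regular}.

Suppose first that $\omega\ge2\theta^2$, and take $L=\theta^2\epsilon$. Part (a) of Lemma \ref{first}, in which now $L'=0$, combines with \eqref{sub}--\eqref{xi} to give $\min\{1,\beta_1+\ell\}\le\beta_2+\theta^2$. By \eqref{phase} this forces $\beta_2\ge1-\theta^2$. Part (b) similarly gives $\beta_1\le1-\ell+\theta^2$. So $\beta_2-\beta_1\ge\ell-2\theta^2$, contradicting \eqref{phase}.

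Now suppose that \eqref{caseb} holds. By \eqref{sub} we have $\beta_3\le\xi_3+\epsilon$. So \eqref{phase}, \eqref{xi}, and \eqref{side} give
$$
\beta_3-\ell\le\xi_2-\kappa/2,\qquad\beta_3-2\ell\le\xi_1.
$$
Let $v'=v+\omega^+\epsilon\,e_1$. Then $q(v')\ge p(v')$, and $h(v')-h(v'-\eta e_3)\le\beta_3\eta$ by submodularity. Apply part (a) to $h^*$ at $\overline{v'}$, with $L=\theta\epsilon$. For some $L'\in[0,2L]$ we obtain
$$
h\big(v'+(L',L,0)\big)-h(v')\le(\beta_3-\ell)^+L+(\beta_3-2\ell)^+L'+o(\epsilon).
$$
By \eqref{sub}, the left side is at least $\xi_2L+\xi_1L'-O(\theta^2\epsilon)$. Hence $\xi_2\le(\xi_2-\kappa/2)^++O(\theta)$, which forces $\xi_2=O(\theta)$. It then follows from \eqref{side} that $\xi_3=O(\theta)$ and $|\omega|=O(\theta)$.

Finally, apply part (a) to $h$ at $v''=v-(-\omega)^+\epsilon\,e_3$, with $L=\theta^{1/2}\epsilon$. Its hypotheses hold by \eqref{steps} and submodularity. With \eqref{sub} it gives
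$$
\ell\,\theta^{1/2}\epsilon-o(\epsilon)\le h(v)-h\big(v''-(0,L,L')\big)=O(\theta\epsilon).
$$
Since $\ell>\kappa$, this contradicts the choice of $\theta$. So $(H,G)$ is sorted when $\epsilon$ is small enough, and Lemma \ref{second} is proved.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BH} T. B\'enard and W. He, {\it Multislicing and effective equidistribution for random walks on some homogeneous spaces}, arXiv:2409.03300.

\bibitem{BDG} J. Bourgain, C. Demeter, and L. Guth, {\it Proof of the main conjecture in Vinogradov's mean value theorem for degrees higher than three}, Ann. of Math. {\bf 184} (2016), 633--682.

\bibitem{CPZ} A. Cohen, C. Pohoata, and D. Zakharov, {\it Lower bounds for incidences}, Invent. Math. {\bf 240} (2025).

\bibitem{F} K. Falconer, {\it Fractal Geometry: Mathematical Foundations and Applications}, Wiley, 1990.

\bibitem{FO} K. F\"assler and T. Orponen, {\it On restricted families of projections in $\bbR^3$}, Proc. London Math. Soc. {\bf 109} (2014), 353--381.

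\bibitem{G6} S. Gan, S. Guo, L. Guth, T. L. J. Harris, D. Maldague, and H. Wang, {\it On restricted projections to planes in $\bbR^3$}, Amer. J. Math. {\bf 148} (2026), 915--960.

\bibitem{GGM} S. Gan, L. Guth, and D. Maldague, {\it An exceptional set estimate for restricted projections to lines in $\bbR^3$}, J. Geom. Anal. {\bf 34} (2024), Paper No. 15.

\bibitem{H} T. L. J. Harris, {\it Exceptional sets for length under restricted families of projections onto lines in $\bbR^3$}, arXiv:2408.04885.

\bibitem{HS} M. Hochman and P. Shmerkin, {\it Local entropy averages and projections of fractal measures}, Ann. of Math. {\bf 175} (2012), 1001--1059.

\bibitem{KM} R. Kaufman and P. Mattila, {\it Hausdorff dimension and exceptional sets of linear transformations}, Ann. Acad. Sci. Fenn. Ser. A I Math. {\bf 1} (1975), 387--392.

\bibitem{M} H. B. Mann, {\it A proof of the fundamental theorem on the density of sums of sets of positive integers}, Ann. of Math. {\bf 43} (1942), 523--527.

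\bibitem{OO} D. Oberlin and R. Oberlin, {\it Application of a Fourier restriction theorem to certain families of projections in $\bbR^3$}, J. Geom. Anal. {\bf 25} (2015), 1476--1491.

\bibitem{OS} T. Orponen and P. Shmerkin, {\it Projections, Furstenberg sets, and the $ABC$ sum-product problem}, J. Amer. Math. Soc. {\bf 39} (2026).

\bibitem{PYZ} M. Pramanik, T. Yang, and J. Zahl, {\it A Furstenberg-type problem for circles, and a Kaufman-type restricted projection theorem in $\bbR^3$}, arXiv:2207.02259.

\bibitem{RW} K. Ren and H. Wang, {\it Furstenberg sets estimate in the plane}, arXiv:2308.08819.

\bibitem{X} X. Xie, {\it Falconer estimate for circular and cinematic Furstenberg problem}, arXiv:2610.35213.

\end{thebibliography}

\end{document}
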